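\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Property}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}

\newcommand{\prf}{\noindent\underline{Proof:}\ }
\newcommand{\finprf}{\null\hfill\rule{5pt}{5pt}\par\medskip}
\newcommand{\mb}[1]{\quad\mbox{#1}\quad}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\ch}{{\cal H}}
\newcommand{\cd}{{\cal D}}
\newcommand{\om}{\omega}
\newcommand{\vph}{\varphi}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}
{\LARGE\sffamily Yangian symmetry and anomalous spin transport\\[.21cm]
in the Heisenberg chain}

\vspace{8mm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the isotropic spin-$\frac12$ Heisenberg chain in zero
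field, at any positive or infinite temperature and for both signs of
the coupling. We first prove that its spin Drude weight vanishes. Then
we prove that the Green-Kubo integral for the spin diffusion constant
diverges, and that the time-dependent diffusion constant grows at
least like $t^{2-\sqrt3}$ along a sequence of times. Spin transport is
thus neither ballistic nor diffusive. The predicted law $t^{1/3}$ is
not reached. The proofs use a truncation of the bilocal Yangian
generator, and no Bethe Ansatz. They also apply to the $su(N)$ chains
and to the Hubbard model, at all positive temperatures for the Drude
weight and at infinite temperature for the divergence.
\end{abstract}

\section{Introduction}

The Heisenberg chain is the oldest quantum integrable model, but the
way it transports spin at positive temperature has long been debated
(see \cite{review} for a review). Let $\sigma(t)^2$ be the increase,
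after a time $t$, of the second spatial moment of the spin correlation
function in zero field. Transport is ballistic when the Drude weight
$\lim\sigma(t)^2/t^2$ is positive, and diffusive when $\sigma(t)^2/t$
has a finite positive limit. Numerical work \cite{Zni,LZP} and
experiments \cite{exp} indicate that neither holds, and that
$\sigma(t)^2$ grows like $t^{4/3}$. A kinetic argument for this
exponent was given in \cite{GV}, and the same law is expected in
integrable chains with other non-Abelian symmetries \cite{superuni}.

Much less has been proved. Conserved charges bound the Drude weight
from below \cite{Maz}, and this gives ballistic transport in
easy-plane chains \cite{Pro11}. An upper bound by that route would
require a complete list of charges. At the isotropic point, Bethe
Ansatz calculations have supported both a vanishing \cite{Zot,CPC} and
a non-vanishing \cite{BFKS} weight. The first answer is now generally
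accepted, but its derivations assume the string hypothesis or the
completeness of a family of charges.

In the other direction, the closest earlier work is that of Prosen
\cite{Pro14}. He used a quadratically extensive, almost conserved
operator to bound the high temperature diffusion constants of the
Heisenberg and Hubbard chains from below by a positive constant. A
related bound \cite{MKP} was found to diverge when evaluated with the
Thermodynamical Bethe Ansatz \cite{IDMP}. Doyon \cite{Doy} developed a
general theory of such quadratic charges, and obtained bounds on
superdiffusive exponents under additional clustering assumptions. We
know of no unconditional proof that the Drude weight vanishes, nor
that $\sigma(t)^2/t$ grows like a power of $t$.

The aim of this article is to prove both statements. For the
Heisenberg chain at any temperature in $(0,\infty]$, we show that for
large $t$
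\begin{equation}\label{summary}
\sigma(t)^2\le\frac{C\,t^2}{\log t}\,,\qquad
\sup_{0<s\le t}\frac{\sigma(s)^2}{s}\ge c\,t^{1/4}\,,\qquad
\limsup_{t\to\infty}\frac{\sigma(t)^2}{t^{3-\sqrt3}}>0
\end{equation}
and that the Green-Kubo integral is infinite. The exponent
$3-\sqrt3=1.267\ldots$ is below the expected $4/3$, which remains
open.

Our starting point is the construction by Caudrelier and Ragoucy
\cite{CR} of the super-Yangian symmetry of the non-linear
super-Schr\"odinger equation, which extends \cite{MuWa,MRSZ}. Their
first non-trivial generator is a local term plus a product of two
densities with the kernel $sg(x-y)$, the two being adjusted so that
the sum commutes with the Hamiltonian. Generators of the same form
exist on the lattice \cite{Ber,UK}, and this is the only consequence
of integrability that we use. We cut the kernel off at a distance $r$
(section \ref{sec2}). The time derivative of the resulting operator is
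the vector product of the spin current with a distant magnetization.
Multiplying by a second magnetization exhibits the current as a limit
of time derivatives, which gives the upper bound (section \ref{sec3}).
The same formula shows that the slower the spin moves, the longer the
truncated generator survives. As this generator overlaps with the
current, the spin cannot move too slowly (section \ref{sec4}).

\section{Spin chains with Yangian symmetry\label{sec2}}

\subsection{The usual Heisenberg chain and its generalizations}

The Heisenberg Hamiltonian is $H=\pm\sum_xS_x\cdot S_{x+1}$, with a
spin $\frac12$ on each site $x\in\ZZ$. More generally, let each site
carry the same non-trivial finite dimensional representation of
$su(N)$, $N\ge2$, with hermitian generators $S^a$:
\begin{equation}
[S^a,S^b]=if_{abc}S^c\,,\qquad f_{abc}f_{dbc}=N\delta_{ad}
\end{equation}
Here $f$ is totally antisymmetric, and $S^1,S^2,S^3$ are the usual
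generators of an $su(2)$ subalgebra. A \emph{vector} is a family of
operators $A^a$ which transforms like $S^a$ under global $SU(N)$
rotations. For two vectors we set $A\cdot B=A^aB^a$ and
$(A\times B)^a=f_{abc}A^bB^c$. The translate of $A=A_0$ by $x$ sites is
written $A_x$. An operator is local if it has finite support, and
$\|A\|_\infty$ is its operator norm.

We take $H=\sum_xh_x$, where $h$ is hermitian, acts on the sites $0,1$
and commutes with $S_0+S_1$. We write $A(t)$ for the time evolution in
infinite volume, and $\dot A=i[H,A]$. The spin current is
\begin{equation}\label{current}
j=i[h,S_1]=-i[h,S_0]\mb{so that}\dot S_x=j_{x-1}-j_x
\end{equation}

\begin{defi}
The chain is Yangian invariant if there are local hermitian vectors
$q$ and $b$ such that
\begin{equation}\label{Yang}
i[h,S_0\times S_1]+\dot q=b_{-1}-b
\end{equation}
\end{defi}
This says that the formal sum $\sum_xq_x+\sum_{x<y}S_x\times S_y$
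commutes with $H$. It is the lattice counterpart of the generator
$Q^{(1)}_\sigma$ in section 4.1 of \cite{CR}.

We have two families of examples. The $su(N)$ chain is built on the
fundamental representation, with $h=\eps\,S_0\cdot S_1$ and
$\eps=\pm1$. For $N=2$ it is the Heisenberg chain. The Hubbard model
has $N=2$, $S$ is the electron spin, and
\begin{equation}
h=K+UD_0-\mu\,(n_{0\uparrow}+n_{0\downarrow})\,,\quad
K=-\sum_{\alpha=\uparrow,\downarrow}
(c^\dagger_{0\alpha}c_{1\alpha}+c^\dagger_{1\alpha}c_{0\alpha})\,,\quad
D_x=n_{x\uparrow}n_{x\downarrow}
\end{equation}
with $U\neq0$ and $\mu\in\RR$. The Jordan-Wigner transformation turns
it into a chain of the above type, with site space $\CC^4$. The
following fact is known \cite{Ber,UK}, and we check it in our
notation.

\begin{prop}
The $su(N)$ chain is Yangian invariant with $q=0$. The Hubbard model
is Yangian invariant with $q=j/U$.
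\end{prop}
\prf For the $su(N)$ chain, $S_0\cdot S_1=\frac12(P-\frac1N)$ where
$P$ permutes the two sites, and $S_0\times S_1=i[S_0\cdot S_1,S_1]$.
Hence
$$
i[h,S_0\times S_1]=-\frac\eps4\,[P,[P,S_1]]=\frac\eps2\,(S_0-S_1)
$$

For the Hubbard model, we claim that
\begin{equation}\label{hub}
i[K,S_0\times S_1]+i[D_0+D_1,j]=0
\end{equation}
Both terms vanish unless the two sites hold two electrons in total. In
that sector, fix a component $a$, let $|s\ra$ be the normalized
singlet with one electron on each site, and put $|d\ra=K|s\ra$,
$|t\ra=\frac12(S_1^a-S_0^a)|s\ra$. Then $K=|d\ra\la s|+|s\ra\la d|$ and
$\frac12(S_1^a-S_0^a)=|t\ra\la s|+|s\ra\la t|$, so that
$$
j^a=i\big(|d\ra\la t|-|t\ra\la d|\big)\,,\qquad
(S_0\times S_1)^a=-i\big(|s\ra\la t|-|t\ra\la s|\big)
$$
As $D_0+D_1$ is $1$ on $|d\ra$ and $0$ on $|t\ra$, the two terms of
(\ref{hub}) are $\pm(|d\ra\la t|+|t\ra\la d|)$.

It remains to consider $i[\sum_xK_x,j]$. The total hopping term and the
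total current are translation invariant fermion bilinears whose
one-particle operators commute. This commutator is therefore a finite
bilinear whose coefficients add up to zero along each diagonal, and it
has the form $b_{-1}-b$.
\finprf

From now on the chain is Yangian invariant.

\subsection{Thermal states and transport coefficients}

We fix an inverse temperature $0\le\beta<\infty$. The letters $C,c,v$
denote positive constants, which may depend on the chain and on
$\beta$, and may change from line to line. An operator is
\emph{exponentially localized} if, for all $n$, it lies within
$Ce^{-cn}$ in norm of an operator supported in $[-n,n]$. We use two
classical results.

\medskip
\noindent\textbf{Gibbs states in one dimension} (Araki \cite{Ara}, see
also \cite{BCP}). For local $A$, the function $z\mapsto A(z)$ is
entire, and $A(z)$ is exponentially localized, uniformly for bounded
$z$. There is a unique state $\om$ obeying the KMS condition
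$\om(B\,A(i\beta))=\om(AB)$. It is faithful, and it is the limit of the
finite volume Gibbs states. If the support of $A$ lies to the left of
that of $B$, at a distance $d$, then
\begin{equation}\label{cluster}
|\om(AB)-\om(A)\om(B)|\le Ce^{-cd}\,\|A\|_\infty\|B\|_\infty
\end{equation}

\noindent\textbf{Finite propagation speed} (Lieb and Robinson
\cite{LR}). For a fixed local $A$, real $t$ and $n\ge v(1+|t|)$, the
operator $A(t)$ lies within $Ce^{-cn}$ of an operator supported in
$[-n,n]$.

\medskip
By uniqueness, $\om$ is invariant under translations, time evolution
and $SU(N)$. In particular every vector has zero mean. For
exponentially localized operators and $k\in\RR$ we set, as is usual in
hydrodynamics (see e.g. \cite{Doy}),
\begin{equation}
\la A,B\ra_k=\sum_{x\in\ZZ}e^{ikx}
\big(\om(A^*B_x)-\om(A^*)\om(B)\big)\,,\qquad
\|A\|_k^2=\la A,A\ra_k
\end{equation}
This form is positive semi-definite. It defines a Hilbert space
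$\ch_k$, on which time evolution is a strongly continuous unitary
group. We drop the index when $k=0$. In $\ch_0$ an operator is equal to
its translates. For two vectors, $\la A^a,B^b\ra_k$ is a multiple of
$\delta_{ab}$ by Schur's lemma, and $\la A,B\ra_k$ will denote the
coefficient. We show in the appendix that
\begin{equation}\label{chi}
\chi=\|S\|^2>0\mb{and}\la S,j\ra=0
\end{equation}

\begin{defi}
The integrated current and the spreading are
\begin{equation}
J^t=\int_0^tds\,j(s)\mb{and}\sigma(t)=\|J^t\|
\end{equation}
The Drude weight and the regularized Green-Kubo integral are
\begin{equation}
\cd=\lim_{t\to\infty}\frac{\sigma(t)^2}{t^2}\,,\qquad
G(T)={\rm Re}\int_0^\infty dt\,e^{-t/T}\,\la j,j(t)\ra
\end{equation}
\end{defi}
We have left out the conventional factors of $\beta$ and $\chi$. If
$\nu$ is the spectral measure of $j$ in $\ch_0$, then
\begin{equation}\label{spectral}
\sigma(t)^2=\int\frac{4\sin^2(\lambda t/2)}{\lambda^2}\,d\nu(\lambda)\,,
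\qquad G(T)=\int\frac{T^{-1}\,d\nu(\lambda)}{\lambda^2+T^{-2}}
\end{equation}
Thus $\cd=\nu(\{0\})$ is the time average of $\la j,j(t)\ra$. From
(\ref{current}) we get
\begin{equation}\label{cont}
\|S(t)-S\|_k=|1-e^{ik}|\;\|J^t\|_k
\end{equation}
Expanding the square of (\ref{cont}) at order $k^2$ gives the
interpretation used in the introduction:
$$
\sigma(t)^2=\sum_xx^2\,{\rm Re}\,
\big(\om(S^3_0S^3_x(t))-\om(S^3_0S^3_x)\big)
$$

\subsection{Truncated Yangian generators}

Fix a smooth function $\vph:\RR\to[0,1]$, equal to $1$ on
$(-\infty,1]$ and to $0$ on $[2,\infty)$. Here and below, $r$ is an
integer larger than a suitable constant $r_0$. We put
$\vph_y=\vph(y/r)$ and $w_y=\vph_y-\vph_{y+1}$. The weights $w_y$ are
supported in $r\le y<2r$, are bounded by $C/r$, and add up to $1$.

\begin{defi}
The truncated Yangian generator is the local vector
\begin{equation}
Q^r=q+\sum_{y\ge1}\vph_y\,S_0\times S_y
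\end{equation}
\end{defi}

\begin{prop}\label{propQ}
One has $\dot Q^r=Y+B_{-1}-B$, where
\begin{equation}\label{defY}
Y=\sum_{y\ge1}w_y\,\big(j_0\times S_{y+1}+j_y\times S_0\big)\,,\qquad
B=b+\sum_{y\ge1}\vph_y\,j_0\times S_{y+1}
\end{equation}
Moreover $\|Q^r\|\le C\sqrt r$ and $\|\dot Q^r\|=\|Y\|\le C/\sqrt r$.
\end{prop}
\prf By (\ref{current}),
$$
\dot Q^r=\dot q+\sum_{y\ge1}\vph_y\,
\big((j_{-1}-j_0)\times S_y+S_0\times(j_{y-1}-j_y)\big)
$$
The only products whose factors overlap are
$-j_0\times S_1+S_0\times j_0=i[h,S_0\times S_1]$. Together with
$\dot q$, they give $b_{-1}-b$ by (\ref{Yang}). The other terms are
$$
\sum_{y\ge1}\big(\vph_y\,j_{-1}\times S_y-\vph_{y+1}\,j_0\times S_{y+1}
-w_y\,S_0\times j_y\big)
$$
Inserting $\vph_{y+1}=\vph_y-w_y$ and $S_0\times j_y=-j_y\times S_0$,
we obtain (\ref{defY}). The bounds follow from lemma \ref{moments} in
the appendix.
\finprf

\section{Vanishing of the Drude weight\label{sec3}}

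\subsection{The current as a limit of time derivatives}

The operator $Y$ is a current times a spin. To remove the spin, we
contract it with the magnetization of a larger interval. We define
\begin{equation}
M=\sum_{z\in\ZZ}\vph\Big(\frac{|z|}{4r}\Big)S_z\,,\qquad
Z^r=Q^r\times M\,,\qquad R^r=j+\frac{1}{2N\chi}\,\dot Z^r
\end{equation}
The vector $R^r$ is supported in $[-9r,9r]$, and its operator norm is
at most $Cr^2$.

\begin{lem}\label{lemR}
One has $\|Z^r\|\le Cr$ and $\|R^r\|\le C$. If $A$ is supported in an
interval of length at most $r/10$, then for each component $a$
\begin{equation}\label{orth}
|\la A,(R^r)^a\ra|\le Ce^{-cr}\,\|A\|_\infty
\end{equation}
\end{lem}
\prf Since $B_{-1}\times M$ is a translate of $B\times M_1$, property
\ref{propQ} gives, in $\ch_0$,
\begin{equation}\label{dotZ}
\dot Z^r=Y\times M+B\times(M_1-M)+Q^r\times\dot M
\end{equation}
The operators $M_1-M$ and $\dot M$ are sums of spins and of currents
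respectively. Their coefficients are $O(1/r)$, and they are supported
outside $(-4r,4r)$. Each term of (\ref{dotZ}) is thus a sum of products
of at most three local operators of zero mean, one of them at the
origin, with coefficients $O(1/r)$. Lemma \ref{moments} gives
$\|\dot Z^r\|\le C$, and likewise $\|Z^r\|\le Cr$.

To prove (\ref{orth}), we may assume that $\om(A)=0$ and that $A$ is
supported in $[0,r/10]$. We have to sum $\om(A_x^*X)$ over $x$, for
each term $X$ of (\ref{dotZ}). We call negligible a quantity bounded by
$Ce^{-cr}\|A\|_\infty$, and write $\simeq$ for equality up to such a
quantity. A sum of polynomially many (in $r$) negligible quantities is
negligible. By (\ref{cluster}), so is the total contribution of
$|x|\ge20r$.

Split $M_1-M$ and $\dot M$ into their left and right parts. The last
two terms of (\ref{dotZ}) become sums of products of two operators of
zero mean, supported in intervals at a distance at least $r$. One of
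these intervals is at a distance at least $r/4$ from the support of
$A_x$. By (\ref{cluster}), these terms are negligible.

The first term of (\ref{dotZ}) is made of products $j^d_uS^e_{u'}M^c$,
where $u,u'\in[0,2r]$ and $|u-u'|\ge r$. We claim that
\begin{equation}\label{contract}
\om\big(A_x^*\,j^d_u\,S^e_{u'}\,M^c\big)\simeq
\chi\,\delta_{ec}\;\om\big(A_x^*\,j^d_u\big)
\end{equation}
Suppose first that $[x,x+r/10]$ is at a distance at least $r/3$ from
$u'$. Let $M'$ be the sum of the $S_z$ with $|z-u'|\le r/6$. All of
them enter $M$ with coefficient $1$. In the terms coming from $M-M'$,
the factor $S^e_{u'}$ is far from all the others, so that they are
negligible. The remaining term factorizes as
$\om(A_x^*j_u^d)\,\om(S^e_{u'}M'^c)$, and the second factor is
exponentially close to $\chi\delta_{ec}$. This gives (\ref{contract}).

Otherwise $[x,x+r/10]$ is at a distance at least $r/3$ from
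$\{u,u+1\}$, and the right hand side of (\ref{contract}) is negligible.
We repeat the argument with $M'$ centered at $u$. The left hand side
becomes $\om(A_x^*S^e_{u'})\,\la j^d,S^c\ra$ up to a negligible error,
and this vanishes by (\ref{chi}). The claim is proved.

We now sum (\ref{contract}) over $x$. The weights in $Y$ add up to $2$,
so that
$$
\la A,(Y\times M)^a\ra\simeq2\chi\,f_{abc}f_{bdc}\,\la A,j^d\ra
=-2N\chi\,\la A,j^a\ra
$$
which is (\ref{orth}).
\finprf

\subsection{Upper bound on the spreading}

By lemma \ref{lemR}, the remainders $R^r$ at well separated scales are
almost orthogonal. Their average is therefore small.

\begin{theo}\label{theoup}
For every Yangian invariant chain and every $0\le\beta<\infty$,
\begin{equation}
\sigma(t)^2\le\frac{C\,t^2}{\log t}\mb{for}t\ge2
\end{equation}
In particular the spin Drude weight $\cd$ vanishes.
\end{theo}
\prf Let $r_i=200^i\,r_0$, with $r_0$ an integer. For $i<l$, the vector
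$R^{r_i}$ is supported in an interval of length $18r_i\le r_l/10$. Lemma
\ref{lemR} gives $|\la R^{r_i},R^{r_l}\ra|\le Cr_i^2e^{-cr_l}$, which
is summable over all pairs $i<l$. Setting
$$
\bar R=\frac1n\sum_{i=1}^nR^{r_i}\,,\qquad
\bar Z=\frac{1}{2N\chi n}\sum_{i=1}^nZ^{r_i}
$$
we get $\|\bar R\|^2\le C/n$ and $\|\bar Z\|\le C\,200^n$. By
definition of $R^r$,
$$
J^t=\int_0^tds\,\bar R(s)-\bar Z(t)+\bar Z
\mb{so that}\sigma(t)\le\frac{Ct}{\sqrt n}+C\,200^n
$$
For large $t$, we take for $n$ the largest integer such that
$200^n\le\sqrt t$. For bounded $t$, we use $\sigma(t)\le t\|j\|$.
\finprf

Note that for the Hubbard model at half filling ($\mu=U/2$), the map
$c_{x\downarrow}\to(-1)^xc^\dagger_{x\downarrow}$ exchanges spin and
charge and changes the sign of $U$. Theorem \ref{theoup} thus also
shows that the charge Drude weight vanishes at half filling, in zero
field and at every positive temperature.

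\section{Superdiffusion\label{sec4}}

We now show that an upper bound on $\sigma$ forces $Q^r$ to be almost
conserved for a long time. It is convenient to work with regular upper
bounds.

\begin{defi}
A majorant up to time $T$ is a function $\Phi:[1,T]\to[1,\infty)$ such
that $\sigma\le\Phi$ on $[1,T]$ and $\Phi(s)/s^{1/4}$ is
non-decreasing.
\end{defi}
In this section, the constants $C$ and $r_0$ do not depend on $\Phi$ or
$T$.

\subsection{The current at small wave number}

Let $F_t(k)=\|J^t\|_k$, so that $\sigma(t)=F_t(0)$. Since time
evolution is unitary on $\ch_k$, we have, uniformly in $k$,
\begin{equation}\label{subadd}
F_t(k)\le Ct\mb{and}F_{t+t'}(k)\le F_t(k)+F_{t'}(k)
\end{equation}

\begin{lem}\label{lemk}
If $\Phi$ is a majorant up to time $T$, then
\begin{equation}
F_t(k)\le C\,\Phi(t)\,(1+|k|t)\mb{for}1\le t\le T\,,\ k\in\RR
\end{equation}
\end{lem}
\prf Let $g(t)=1+\sup_kF_t(k)/(1+|k|t)$. By the finite propagation
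speed and (\ref{cluster}), the $x$-th Fourier coefficient of $F_t^2$ is
bounded by $Ct^2e^{-c|x|}$ for $|x|\ge vt$. Hence $F_t^2=p+e$, where $p$
is a trigonometric polynomial of degree at most $vt$, and
$|e|+|e''|\le C$. In particular $|p(k)|\le Cg(t)^2(1+|k|t)^2$ on $\RR$.

Choose a Schwartz function $\zeta$ whose Fourier transform is $1$ on
$[-v,v]$. Then
$$
p(k)=\int_\RR dk'\;t\,\zeta\big(t(k-k')\big)\,p(k')
$$
Differentiating twice, we find $|(F_t^2)''(k)|\le Ct^2g(t)^2$ for
$|k|\le1/t$. For these values of $k$, Taylor's formula gives
$$
F_t(k)^2\le F_t(k)^2+F_t(-k)^2\le2\sigma(t)^2+Ck^2t^2g(t)^2
$$
For $|k|\ge1/t$, the definition of $g$ gives $F_t(k)\le2|k|t\,g(t)$.
There is thus a constant $C_0$ such that
$$
F_t(k)\le2\sigma(t)+C_0\,|k|t\,g(t)\mb{for all}k\in\RR\,,\ t\ge1
$$
For an integer $L$ we have $F_{Lt}\le LF_t$ by (\ref{subadd}), and
therefore
$$
g(Lt)\le1+2L\sigma(t)+C_0\,g(t)
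$$
The constant $C_0$ does not depend on $L$, so we can fix $L\ge2$ with
$L^{1/4}\ge2C_0$. Since $\Phi(Lt)\ge L^{1/4}\Phi(t)$, we get
$$
\frac{g(Lt)}{\Phi(Lt)}\le1+2L+\frac12\,\frac{g(t)}{\Phi(t)}
\mb{for}1\le t\le T/L
$$
As $g\le C$ on $[1,L]$ by (\ref{subadd}), induction shows that
$g\le C\Phi$ on $[1,T]$.
\finprf

\subsection{Lifetime of the truncated generators}

Property \ref{propQ} gives $\|Q^r(t)-Q^r\|\le Ct/\sqrt r$. Up to times
of order $r$, the two factors of $Y$ evolve independently. This allows
us to replace $t$ by $\Phi(t)$.

\begin{lem}\label{lemlife}
If $\Phi$ is a majorant up to time $T$ and $r_0\le r\le T$, then
\begin{equation}
\|Q^r(t)-Q^r\|\le
\begin{cases}
C\,\Phi(t)\,r^{-1/2}&\mbox{for }1\le t\le r\\
C\,t\,\Phi(r)\,r^{-3/2}&\mbox{for }t\ge r
\end{cases}
\end{equation}
\end{lem}
\prf The left hand side is subadditive in $t$, and $\Phi$ is
increasing. Cutting $[0,t]$ into equal parts, we see that it is enough
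to prove the first bound for $1\le t\le c_0r$, with a small constant
$c_0$. We choose $c_0$ such that, for $0\le s\le c_0r$, the operators
$j(s)$ and $S(s)$ lie within $Ce^{-cr}$ of operators supported in
$[-r/20,r/20]$.

In $\ch_0$ we have $Q^r(t)-Q^r=\int_0^tds\,Y(s)$. After translating
its terms, each component of $Y$ is a fixed linear combination of
operators
$$
X=\sum_y\psi_y\;j^b_0\,S^c_y\,,\qquad b\ne c
$$
where $\psi_y=w_{y-1}$ or $\psi_y=w_{-y}$. They have zero mean by
$SU(N)$ invariance. We treat the first case, in which $\psi$ is
supported in $[r,2r]$. The second one only differs by the exchange of
left and right. We omit the indices $b,c$.

For $0\le s,s'\le t$ and $y,y'\in[r,2r]$, we claim that
\begin{equation}\label{facto}
\begin{split}
&\om\big(S_y(s)\,j_0(s)\,j_x(s')\,S_{x+y'}(s')\big)\\
&\qquad=\om\big(j_0(s)j_x(s')\big)\;\om\big(S_y(s)S_{x+y'}(s')\big)
+O\big(e^{-c(r+|x|)}\big)
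\end{split}
\end{equation}
If $|x|<r/4$ and $|x+y'-y|<r/4$, the points $0,x$ are at a distance at
least $r/2$ from the points $y,x+y'$, and (\ref{facto}) follows from
(\ref{cluster}). If $|x|\ge r/4$, the leftmost of the four points is at
a distance at least $r/4$ from the other three. If $|x+y'-y|\ge r/4$,
the same is true of the rightmost one. In these two cases both sides
are $O(e^{-cr})$, because $j$ and $S$ have zero mean. Finally, for
$|x|\ge10r$ we localize the operators within a radius $|x|/20$ and use
$\om(S_yj_0)=0$. Both sides are then $O(e^{-c|x|})$. This proves
(\ref{facto}).

We multiply (\ref{facto}) by $\psi_y\psi_{y'}$, sum over $x,y,y'$ and
integrate over $s,s'$. With $\hat\psi(k)=\sum_y\psi_ye^{iky}$, the
result reads
\begin{equation}\label{tensor}
\Big\|\int_0^tds\,X(s)\Big\|^2=\int_{-\pi}^\pi\frac{dk}{2\pi}\,
|\hat\psi(k)|^2\,\Big\|\int_0^tds\;j(s)\otimes S(s)
\Big\|^2_{\ch_k\otimes\ch_{-k}}+O(e^{-cr})
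\end{equation}

To estimate the norm on the right, fix $k$ and let
$$
E(u)=\Big\|\int_0^uds\;j(s)\otimes\big(S(s)-S\big)
\Big\|_{\ch_k\otimes\ch_{-k}}
$$
In $E(2u)$, we write $S(s)-S=(S(s)-S(u))+(S(u)-S)$ for $s\ge u$. By
unitarity of the time evolution and (\ref{cont}),
$$
E(2u)\le2E(u)+|k|\,F_u(k)\,F_u(-k)
$$
Moreover $E(u)=O(u^2)$ as $u\to0$. Set $\Lambda=\Phi(t)(1+|k|t)$. Lemma
\ref{lemk} and (\ref{subadd}) give $F_u(\pm k)\le C\min(u,\Lambda)$ for
$0<u\le t$. Iterating, and summing over $u=t/2,t/4,\ldots$, we obtain
$$
E(t)\le C|k|t\sum_u\frac{\min(u,\Lambda)^2}{u}\le C|k|t\,\Lambda
$$
The norm in (\ref{tensor}) is at most $F_t(k)\|S\|_{-k}+E(t)$, hence at
most $C\Phi(t)(1+|k|r)^2$. Since $\vph$ is smooth, summation by parts
gives $|\hat\psi(k)|\le C(1+|k|r)^{-4}$ on $[-\pi,\pi]$. Therefore
(\ref{tensor}) is bounded by $C\Phi(t)^2/r$.
\finprf

\subsection{Lower bounds on the spreading}

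\begin{defi}
The overlap of the Yangian generator with the current is
\begin{equation}\label{kappa}
\kappa=\lim_{r\to\infty}\la Q^r,j\ra
=\la q,j\ra+\sum_{y\ge1}\la S_0\times S_y,j\ra
\end{equation}
\end{defi}
The series converges absolutely. Indeed, by (\ref{cluster}), the mean
of a product of three local operators of zero mean decays
exponentially with the largest distance between them.

The next statement is a finite time form of Mazur's argument
\cite{Maz,Pro14}. Its new feature is that the error terms are
themselves controlled by $\sigma$.

\begin{prop}\label{master}
Suppose that $\kappa\neq0$. If $\Phi$ is a majorant up to time $T$ and
$r_0\le r\le T$, then
\begin{equation}\label{key}
\frac1C\ \le\ \frac{\sqrt r\,\sigma(T)}{T}
+\frac1{\sqrt r}\Big(1+\sum_{1\le s\le r}\frac{\Phi(s)\sigma(s)}{s}\Big)
+\frac{\Phi(r)}{r^{3/2}}\sum_{r<s<T}\sigma(s)
\end{equation}
where the sums run over the times $s=2^{-n}T$, $n\ge1$.
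\end{prop}
\prf We have $J^{2s}=J^s+J^s(s)$, and $J^s/s\to j$ in $\ch_0$ as
$s\to0$. Hence
$$
j=\frac{J^T}{T}+\sum_s\Big(\frac{J^s}{s}-\frac{J^{2s}}{2s}\Big)
=\frac{J^T}{T}+\sum_s\frac{J^s-J^s(s)}{2s}
$$
We take the scalar product with $Q^r$, and move the time evolution onto
$Q^r$:
$$
|\la Q^r,j\ra|\le\|Q^r\|\,\frac{\sigma(T)}{T}
+\sum_s\|Q^r(s)-Q^r\|\,\frac{\sigma(s)}{2s}
$$
The left hand side is at least $|\kappa|/2$ if $r_0$ is large. Property
\ref{propQ} bounds $\|Q^r\|$, and shows that the times $s<1$ contribute
at most $C/\sqrt r$. For the other times we use lemma \ref{lemlife}.
\finprf

Three choices of $\Phi$ and $r$ now give the main result of this
section.

\begin{theo}\label{theolow}
For a Yangian invariant chain with $\kappa\neq0$, one has
\begin{eqnarray}
&&\sup_{0<s\le T}\frac{\sigma(s)^2}{s}\ \ge\ c\,T^{1/4}
\mb{for all large}T\label{low1}\\
&&\limsup_{t\to\infty}\frac{\sigma(t)^2}{t^{3-\sqrt3}}\ >\ 0\label{low2}\\
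&&\lim_{T\to\infty}G(T)\ =\ +\infty\label{low3}
\end{eqnarray}
\end{theo}
\prf In each case, $\eta\in(0,1)$ is fixed and $T$ tends to infinity.

Suppose that the supremum in (\ref{low1}) is at most $\eta T^{1/4}$ for
arbitrarily large $T$. Then $\Phi(s)=(\eta T^{1/4}s)^{1/2}$ is a
majorant up to these times. We take $r=\lceil T^{3/4}\rceil$. The three
terms of (\ref{key}) are bounded by $C\sqrt\eta$, $CT^{-1/8}\log T$ and
$C\eta$. This is impossible for small $\eta$, which proves
(\ref{low1}).

Next, let $a=(3-\sqrt3)/2$, so that $(2-a)(1-a)=\frac12$, and suppose
that $\sigma(s)=o(s^a)$. For a suitable $C_\eta\ge1$, the function
$\Phi(s)=\eta s^a+C_\eta s^{1/4}$ is a majorant up to any time. We take
$T=r^{2-a}$. For large $r$, the three terms of (\ref{key}) are bounded
by
$$
C\eta\,r^{\frac12-(2-a)(1-a)}=C\eta\,,\qquad C\,r^{2a-\frac32}\,,\qquad
C\eta^2\,r^{a-\frac32+a(2-a)}=C\eta^2
$$
Since $2a<\frac32$, this is again impossible for small $\eta$, and
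(\ref{low2}) follows.

Finally, (\ref{spectral}) and the inequality
$\min(T^2,4/\lambda^2)\le5/(\lambda^2+T^{-2})$ show that
$\sigma(s)^2\le5T\,G(T)$ for $s\le T$. If (\ref{low3}) fails, there is a
constant $\gamma$ such that $\sigma\le\Sigma=\gamma\sqrt T$ on $[0,T]$,
for arbitrarily large $T$. Theorem \ref{theoup} also gives
$\sigma(s)\le\eta s+C_\eta$, with $C_\eta\ge1$. Thus
$\sigma(s)\le\min(\eta s,\Sigma)+C_\eta$ on $[0,T]$, and
$$
\Phi(s)=\min\big(\eta s,\ \Sigma^{3/4}(\eta s)^{1/4}\big)+C_\eta s^{1/4}
$$
is a majorant up to time $T$. Summing geometric series on each side of
$s=\Sigma/\eta$, we find
$$
\sum_{1\le s<T}\frac{\Phi(s)\sigma(s)}{s}\le C\eta\,\Sigma+C'_\eta\,T^{1/4}
$$
where the last term collects all the products containing $C_\eta$. We
take $r=\lceil\eta T\rceil$. The first two terms of (\ref{key}) are at
most $C\gamma\sqrt\eta+o(1)$. The third one is $O(T^{-3/8})$, since
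$\Phi(r)=O(T^{5/8})$ and the number of times $s>r$ stays bounded. A
small $\eta$ gives a contradiction.
\finprf

\subsection{Computation of the overlap}

It remains to check the hypothesis of theorem \ref{theolow}.

\begin{prop}\label{propkappa}
One has $\kappa\neq0$ in the following cases:
\begin{itemize}
\item[(i)] the $su(N)$ chains and the Hubbard model, at $\beta=0$;
\item[(ii)] the ferromagnetic ($\eps=-1$) $su(N)$ chains, for all
$\beta>0$;
\item[(iii)] the antiferromagnetic ($\eps=1$) Heisenberg chain, for
all $\beta>0$.
\end{itemize}
\end{prop}
\prf At $\beta=0$, the state $\om$ is the normalized trace. For the
$su(N)$ chain $j=\eps\,S_0\times S_1$. Only $y=1$ contributes to
(\ref{kappa}), and $\kappa=\eps\,\om((j^3)^2)\ne0$. For the Hubbard
model, $S_0\times S_y$ preserves the number of electrons on each site,
while $j$ moves one electron. The series vanishes, and
$\kappa=\om((j^3)^2)/U\ne0$.

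Consider now the $su(N)$ chain at $\beta>0$, and let
$\Gamma(y)=\om(S^3_0S^3_y)$. Summing over $a$, we have
$[S^a_y,(S_0\times S_y)^a]=-iN\,S_0\cdot S_y$. We apply lemma
\ref{lemKMS} to $A=Q^r$. Since $\|\dot Q^r\|\to0$, we get
\begin{equation}\label{kappabeta}
\kappa=-\frac N\beta\sum_{y\ge1}y\,\Gamma(y)
\end{equation}
The mean energy $\om(h)=\eps(N^2-1)\Gamma(1)$ is non-increasing in
$\beta$, and vanishes at $\beta=0$ with a negative derivative. Hence
$\eps\,\Gamma(1)<0$.

If $\eps=-1$, the finite volume operator $e^{-\beta H}$ is a
combination of permutations of the sites with non-negative
coefficients. For a permutation $\pi$, the trace of $\pi S^3_0S^3_y$ is
positive if $0$ and $y$ lie in the same cycle, and zero otherwise. Thus
$\Gamma(y)\ge0$ and $\Gamma(1)>0$, so that $\kappa<0$.

If $\eps=1$ and $N=2$, we use reflection positivity \cite{DLS}. On the
interval $[1-n,n]$, rotate the spins of the right half by the angle
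$\pi$ around the second axis. The two halves keep real Hamiltonians
which are mirror images, and the central bond becomes
$$
-\big(S^1_0S^1_1+(iS^2_0)(iS^2_1)+S^3_0S^3_1\big)
$$
where $S^1,iS^2,S^3$ are real matrices. By the Trotter formula, the
product of a real operator on one half with its mirror image has a
non-negative mean. Undoing the rotation and letting $n\to\infty$, we
obtain
$$
-\sum_{x,y\ge1}\xi_x\xi_y\,\Gamma(x+y-1)\ge0
$$
for all finitely supported real sequences $\xi$. By Hamburger's
theorem, $-\Gamma(y)=\int\tau^{y-1}d\rho(\tau)$ for $y\ge1$, with a
positive measure $\rho$. As $\Gamma$ decays exponentially, $\rho$ has
compact support in $(-1,1)$. Then
$$
\kappa=\frac2\beta\int\frac{d\rho(\tau)}{(1-\tau)^2}
\ge-\frac{\Gamma(1)}{2\beta}>0
$$
\finprf

Combining theorems \ref{theoup} and \ref{theolow} with property
\ref{propkappa}, we obtain the result announced in the introduction.

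\begin{theo}
For the spin-$\frac12$ Heisenberg chain in zero field, with either sign
of the coupling and any $0\le\beta<\infty$, the spin Drude weight
vanishes, the Green-Kubo integral $G(T)$ tends to infinity, and the
bounds (\ref{summary}) hold. The same is true of the ferromagnetic
$su(N)$ chains for any $0\le\beta<\infty$, and of the antiferromagnetic
$su(N)$ chains and the Hubbard model at $\beta=0$.
\end{theo}

\section*{Conclusion}

We have shown that spin transport in the Heisenberg chain is slower
than ballistic and faster than diffusive at every positive temperature.
Both facts come from the local identity (\ref{Yang}), which expresses
the conservation of one Yangian generator. If a dynamical exponent
exists, in the sense that $\sigma(t)=t^{1/z+o(1)}$, then (\ref{low2})
gives $z\le1+1/\sqrt3=1.577\ldots$

We have not proved that $z$ exists, nor that it equals $3/2$. Our power
law bounds concern a running maximum or a sequence of times, and the
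upper bound improves on ballistic growth only by a logarithm. The loss
in the lower bound comes from lemma \ref{lemlife}, where the
factorization (\ref{facto}) is available only for times of order $r$ at
most. If the first estimate of that lemma held up to times $r^{3/2}$,
the proof of (\ref{low2}) would give the exponent $4/3$. It would also
be interesting to treat the $gl(M|N)$ chains, where fermionic currents
enter $Y$, and the continuum model of \cite{CR}, where the propagation
speed is not bounded.

\appendix
\section{Appendix}

\subsection{Sums of products of local operators}

\begin{lem}\label{moments}
Let $A^{(1)},\ldots,A^{(n)}$ be fixed local operators of zero mean, and
$$
X=\sum_{y_1,\ldots,y_n}W(y_1,\ldots,y_n)\,
A^{(1)}_{y_1}\cdots A^{(n)}_{y_n}\mb{with}|W|\le1
$$
where one prescribed $y_i$ is equal to $0$ and the others run over
$[-9r,9r]$. Then $\|X\|^2\le C\,r^{n-1}$.
\end{lem}
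\prf By (\ref{cluster}), the terms $|x|\ge20r$ in the definition of
$\|X\|^2$ contribute at most $C$. In the other terms we drop
$-|\om(X)|^2$. What remains is bounded by a sum of absolute values of
means of $2n$ local operators. One of them is at the origin, and the
others are at positions in $[-29r,29r]$.

For such a configuration, let $d$ be the largest distance from one of
the $2n$ points to the nearest other point. Applying (\ref{cluster}) on
both sides of a point which realizes $d$, we bound the mean by
$Ce^{-cd}$. Joining the points at a distance at most $d$ produces at
most $n$ groups, one of which contains the origin. There are thus at
most $Cr^{n-1}(1+d)^{2n}$ configurations with a given $d$. Summing over
$d$ ends the proof.
\finprf

\subsection{Consequences of the KMS condition}

\begin{lem}\label{lemKMS}
Let $\beta>0$. For every local hermitian vector $A$ and each $a$ (not
summed),
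\begin{equation}
\Big|\la A,j\ra-\frac1{i\beta}\sum_xx\;\om\big([S^a_x,A^a]\big)\Big|
\le C\,\|\dot A\|
\end{equation}
where $C$ does not depend on $A$.
\end{lem}
\prf Let $V=\sum_{|x|\le n}xS^a_x$. By (\ref{current}),
$$
\dot V=\sum_{x=-n}^{n-1}j^a_x-n\,(j^a_{-n-1}+j^a_n)
$$
The KMS condition gives
$$
\om([V,A^a])=\om\big(A^a\,(V(i\beta)-V)\big)
=i\int_0^\beta du\;\om\big(A^a\,\dot V(iu)\big)
$$
Since $j(iu)$ is exponentially localized, the boundary terms disappear
as $n\to\infty$, and the right hand side tends to
$i\int_0^\beta du\,\la A,j(iu)\ra$. By invariance of $\om$, the
derivative of $\la A,j(iu)\ra$ with respect to $u$ is
$-i\la\dot A,j(iu)\ra$. It is bounded by $C\|\dot A\|$ on $[0,\beta]$.
\finprf

\begin{lem}
The relations (\ref{chi}) hold.
\end{lem}
\prf For $\beta>0$, lemma \ref{lemKMS} with $A=S$ gives $\la S,j\ra=0$,
because $\|\dot S\|=0$. For $\beta=0$, cyclicity of the trace gives
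$\la S,j\ra=i\,\om\big((S^3_0+S^3_1)[h,S^3_1]\big)=0$.

To prove that $\chi>0$, let $A=S^1_0+iS^2_0$, $A'=A(-i\beta)$ and
$V=\sum_{|x|\le n}S^3_x$. The KMS condition gives
$$
\om(VA^*A)=\om(A'VA^*)=\om(VA'A^*)-\om([V,A']A^*)
$$
Rotations commute with the time evolution and $A'$ is exponentially
localized, so that $[V,A']\to A'$ as $n\to\infty$. In this limit,
$$
\la S^3,A'A^*-A^*A\ra=\om(A'A^*)=\om(A^*A)>0
$$
By the Cauchy-Schwarz inequality, $\|S^3\|\neq0$.
\finprf

\end{document}
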